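\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,scale={0.74,0.78}]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\rE}{\mathrm E}
\newcommand{\rP}{\mathrm P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cP}{\mathcal P}
\newcommand{\bZ}{\boldsymbol Z}
\newcommand{\bPsi}{\boldsymbol\Psi}
\newcommand{\bpsi}{\boldsymbol\psi}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\ba}{\boldsymbol a}
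\newcommand{\bw}{\boldsymbol w}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\ind}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\begin{document}

\title[Polynomial chaos beyond $L^2$]{Polynomial chaos and scaling limits\\ of disordered systems beyond $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Caravenna, Sun and Zygouras proved that polynomial chaos expansions converge to a Wiener chaos expansion when their kernels converge and their second moments are suitably bounded. We show that the second moment can be replaced by the $p$-th moment for any $p>1$, but not for $p=1$. For partition functions we go down to $L^1$ and dispense with the kernels. There is a critical disorder strength, the same for all disorder laws, above which mass is lost. Below it, we give a necessary and sufficient condition on the pure system for convergence to a functional of white noise. One ingredient is a Lindeberg principle that makes no assumption on the pure system. We also find the exact tail conditions on the disorder under which the pinning, directed polymer and random field Ising models have their usual scaling limits.
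\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper asks when the partition function of a lattice system in a weak random field converges, as the mesh vanishes, to a functional of white noise. This section is an informal overview. Precise statements are in Sections~\ref{s:general} and~\ref{s:models}, and the proofs occupy Sections~\ref{s:lind} to~\ref{s:proofmodels}. We write $c,C$ for positive constants that may change from line to line.

\subsection{Continuum limits in the $L^2$ regime}

If the spins take two values, the partition function is, up to a prefactor, a multi-linear polynomial of independent random variables, that is, a \emph{polynomial chaos}. Its coefficients are the correlation functions of the pure system. Building on \cite{AKQ,MOO}, Caravenna, Sun and Zygouras \cite[Theorem~2.3]{CSZ} showed that polynomial chaos converges to Wiener chaos under three conditions:
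\begin{enumerate}
\item[(i)] the variables have uniformly integrable squares, and their variances and rescaled means converge;
\item[(ii)] the coefficients of each degree converge in $L^2$;
\item[(iii)] the terms of high degree are uniformly small in $L^2$ (after a slight dilation of the variables, if these are not centered).
\end{enumerate}
Their Theorem~2.5 avoids the dilation under further hypotheses, but still rests on second moments. Second moments can be dominated by rare events. In standard examples they diverge well before the partition function degenerates, see Examples~\ref{ex:rem} and~\ref{ex:cone}.

\subsection{Strategy and results}

We first replace (iii) by a bound on the $p$-th moment, for an arbitrary $p>1$ (Theorem~\ref{t:Lp}). Truncating the expansion at a large degree is then no longer justified. Instead we multiply the variables by a complex number $z$, bound the polynomial in $L^p$ for $z$ near $[0,1]$, and sum the series by analytic continuation. Theorem~\ref{t:converse} is a converse.

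For partition functions we remove both (ii) and (iii). Let $\theta$ be the rescaled disorder strength. We show that uniform integrability holds up to a threshold $\theta_c$ which does not depend on the law of the disorder (Corollary~\ref{c:univ}). Our main result on partition functions, Theorem~\ref{t:L1}, says the following.
\begin{quote}
\emph{For $\theta<\theta_c$, the partition function converges to a functional of white noise if and only if the pure spin field converges in law and its multi-linear observables are insensitive to local averaging. For $\theta>\theta_c$ there is no limit of mean one.}
\end{quote}

The proof starts from a Lindeberg principle (Theorem~\ref{t:lind}). When we exchange one disorder variable for another, we also increase the strength slightly. This creates a second order term of known sign which dominates the error at the same site, so no errors accumulate. We may then take the disorder to be random signs, and study the partition function as a probability density on the discrete cube.

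Finally, \cite[\S1.3, point 4]{CSZ} conjectures how heavy the tails of the disorder may be in the three models treated there. We prove the conjecture for pinning, with an exact logarithmic correction. For the Ising model we show that the exponent $16/7$ is right, for the tail of $|\omega|$, but that the endpoint is excluded. For the nearest neighbor polymer we find the exact condition. For long-range polymers the conjecture is false.

\subsection{Discussion and perspectives}\

\smallskip\noindent\textbf{1. (Earlier work).}
The closest results are two extensions of \cite[Theorem~2.3]{CSZ}. Li, Margarint and Sun \cite{LMS} treat non-binary spins, keeping (ii) and (iii). Gomez \cite{G}, after work of Berger and Lacoin \cite{BL} on polymers, treats stable noise under summability of the $L^q$ norms of the kernels. In both, the limit is a convergent chaos series and the conditions are sufficient ones. Joint convergence with the noise is proved for the Ising model in \cite{BS}. Dey and Zygouras \cite{DZ} identified the tail exponent $6$ for the nearest neighbor polymer, for regularly varying tails. We use a version of their decomposition by the range of the path.

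\smallskip\noindent\textbf{2. (Sources of the methods).}
Analyticity of symmetric Markov semigroups on $L^p$ is due to Stein \cite{St}, and Pisier \cite{P} used analyticity to bound projections on chaoses. Lemma~\ref{l:complex} is an elementary variant that allows a drift. The reduction of bounded degrees to elementary symmetric polynomials is classical \cite{DM}. Noise stability comes from \cite{BKS}. The description of a multiplicative chaos as the density of a randomly shifted Gaussian field is that of Shamov \cite{Sh}, who studies Gaussian fields over a fixed reference measure. Theorem~\ref{t:lind} combines Lindeberg's method with the monotonicity behind Kahane's inequality \cite{RV}. Earlier comparisons between disorder laws have an error that grows with the volume \cite{CH}, or depend on second moments \cite{MOO,CSZ,Ku}.

\smallskip\noindent\textbf{3. (What is not proved).}
We do not identify the limits for $\theta\ge\theta_c$, nor limits that contain randomness other than the white noise. The value of $\theta_c$ has to be found model by model, although any one disorder law can be used for this. Example~\ref{ex:rem} shows that it cannot be read from the continuum limit of the pure system.

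\section{From polynomial chaos to white noise functionals}\label{s:general}

\subsection{Polynomial chaos and white noise}

For $\delta\in(0,1)$ let $\T_\delta\subset\R^d$ be finite. (An infinite expansion is by definition a limit in probability of finite ones, so it can be truncated.) Each $x\in\T_\delta$ lies in a cell. The cells are disjoint and have a common volume $v_\delta$, with $v_\delta\to0$. We identify functions on $\T_\delta$ with functions that are constant on cells and zero elsewhere. Let $\Pi_\delta$ be the orthogonal projection of $L^2(\R^d)$ onto these functions, and define the closed subspace
\[
H:=\{\varphi\in L^2(\R^d):\ \Pi_\delta\varphi\to\varphi\}.
\]
Limits are taken as $\delta\downarrow0$ unless stated otherwise, and we often drop the index $\delta$.

For a multi-linear polynomial $\Psi(z)=\sum_{I\subseteq\T_\delta}\psi(I)z^I$, where $z^I=\prod_{x\in I}z_x$, put $\|\Psi\|^2:=\sum_I\psi(I)^2$ and let $\Psi^{(k)}$ be its part of degree $k$. Its \emph{rescaled kernel} $\bar\psi^{(k)}(x_1,\dots,x_k)$ equals $v_\delta^{-k/2}\psi(\{x_1,\dots,x_k\})$ for distinct sites and $0$ otherwise. Thus $\|\bar\psi^{(k)}\|_{L^2}^2=k!\,\|\Psi^{(k)}\|^2$. Condition (ii) for a family $\Psi_\delta$ reads
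\begin{equation}\tag{K}\label{K}
\bar\psi_\delta^{(k)}\longrightarrow\bpsi^{(k)}\quad\text{in }L^2((\R^d)^k),\text{ for every }k\ge0 .
\end{equation}

Let $W$ be white noise on $\R^d$. Given independent centered variables $\xi=(\xi_{\delta,x})_{x\in\T_\delta}$, set
\[
W_\delta(\varphi):=\sum_x\sqrt{v_\delta}\;\Pi_\delta\varphi(x)\,\xi_x/\|\xi_x\|_2 .
\]
We say that $X_\delta$ \emph{converges to the white noise functional $X$} if $X$ is measurable with respect to $(W(\varphi))_{\varphi\in H}$ and $(X_\delta,(W_\delta(\varphi))_{\varphi\in H})\to(X,(W(\varphi))_{\varphi\in H})$ in finite-dimensional distributions.

\subsection{Convergence of polynomial chaos}

\begin{theorem}[Convergence, $L^p$ case]\label{t:Lp}
Let the $\xi_x$ be independent, with mean zero and variance one. Let $\mu=(\mu_{\delta,x})$ be real numbers with $v_\delta^{-1/2}\mu\to\bmu$ in $L^2(\R^d)$, and assume that
\begin{equation}\label{lindcond}
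\sup_x\E\big[\xi_x^2;\ (\sqrt{v_\delta}+|\mu_x|)\,|\xi_x|>\eta\big]\to0\qquad\text{for every }\eta>0 .
\end{equation}
Let $\Psi_\delta$ satisfy \eqref{K}, and suppose that for some $p\in(1,2]$ and $\rho>1$
\begin{equation}\label{Bp}
\limsup_{\delta\downarrow0}\E|\Psi_\delta(\rho\xi)|^p<\infty .
\end{equation}
Then the $L^p$-valued power series
\begin{equation}\label{series}
\sum_{k\ge0}z^k\bPsi^{(k)},\qquad
\bPsi^{(k)}:=\frac1{k!}\int\bpsi^{(k)}(y_1,\dots,y_k)\prod_{i=1}^k\big(W(\dd y_i)+\bmu(y_i)\dd y_i\big),
\end{equation}
converges near $0$ and extends analytically to a neighborhood of $[0,1]$. Let $\bPsi$ be its value at $z=1$. Then $\Psi_\delta(\xi+\mu)$ converges to the white noise functional $\bPsi$, and $\E|\Psi_\delta(\xi+\mu)|^p\to\E|\bPsi|^p$. The convergence holds jointly for finitely many such families.
\end{theorem}

Condition \eqref{lindcond} is weaker than uniform integrability of the squares, since $\max_x|\mu_x|\to0$. For $p=2$, condition \eqref{Bp} says that $\sum_I\rho^{2|I|}\psi_\delta(I)^2$ stays bounded. After absorbing the variance into the kernel, this case is \cite[Theorem~2.3]{CSZ}. The version of that theorem for centered variables, without dilation, is contained in the next result.

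\begin{theorem}[A converse]\label{t:converse}
Let the $\xi_x$ be independent, with mean zero, variance one and uniformly integrable squares. Suppose that $\Psi_\delta(\xi)$ is bounded in $L^p$ for some $p>1$. Then $\Psi_\delta(\xi)$ converges to a white noise functional if and only if \eqref{K} holds for some kernels $\bpsi^{(k)}$ and
\begin{equation}\label{stable}
\lim_{s\uparrow1}\limsup_{\delta\downarrow0}\E|\Psi_\delta(\xi)-\Psi_\delta(s\xi)|=0 .
\end{equation}
\end{theorem}

Theorem~\ref{t:Lp} fails for $\rho=1$: take random signs and $\Psi_\delta(z)=\prod_xz_x$, with $|\T_\delta|\to\infty$. It also fails for $p=1$, by Example~\ref{ex:rem}.

\subsection{Lindeberg principle for partition functions}

Fix $\lambda_\delta\to0$ with $\lambda_\delta\ge\sqrt{v_\delta}$, and let $J_\delta$ be either $[0,\lambda_\delta]$ or $[-\lambda_\delta,\lambda_\delta]$. The pure system is an arbitrary law $\rP_\delta$, with expectation $\rE_\delta$, for rescaled spins $S=(S_x)\in J_\delta^{\T_\delta}$. Its partition function is the polynomial
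\begin{equation}\label{Z}
Z_\delta(z):=\rE_\delta\Big[\prod_x(1+S_xz_x)\Big].
\end{equation}
A \emph{disorder of strength $\theta>0$} is an array of independent centered variables $\xi_{\delta,x}$ such that $1+s\xi_x\ge0$ for all $s\in J_\delta$ when $\delta$ is small, and
\[
\sup_x|\E\xi_x^2-\theta^2|\to0,\qquad \sup_x\E[\xi_x^2;\lambda_\delta|\xi_x|>\eta]\to0\quad\text{for every }\eta>0 .
\]
One example is $\theta\eps$, where $\eps=(\eps_x)$ always denotes independent uniform signs. Another, for $J_\delta=[0,\lambda_\delta]$, is
\begin{equation}\label{expdis}
\xi_x=\lambda_\delta^{-1}\big(e^{\beta\omega_x-\Lambda(\beta)}-1\big),\qquad\beta=\theta\lambda_\delta,
\end{equation}
where the $\omega_x$ are i.i.d.\ with mean zero, variance one and $\Lambda(t):=\log\E e^{t\omega}<\infty$ near $0$. If $S=\lambda_\delta\sigma$ with $\sigma_x\in\{0,1\}$, this gives the usual $Z_\delta(\xi)=\rE_\delta\exp\sum_x(\beta\omega_x-\Lambda(\beta))\sigma_x$. Spins $\pm1$ lead to \eqref{Z} through $e^{b\sigma}=(1+\sigma\tanh b)\cosh b$.

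\begin{theorem}[Lindeberg principle]\label{t:lind}
Let $\xi,\xi'$ be disorders of strengths $\theta<\theta'$, and let $p\in(0,2]$. There is $\delta_0>0$ such that, for all $\delta<\delta_0$ and all finite non-zero measures $\rP_\delta$ on $J_\delta^{\T_\delta}$,
\[
(p-1)\,\E[Z_\delta(\xi)^p]\le(p-1)\,\E[Z_\delta(\xi')^p].
\]
If both disorders are of the form \eqref{expdis}, then also $\E\log Z_\delta(\xi')\le\E\log Z_\delta(\xi)$ as soon as $\lambda_\delta$ is below a constant that depends only on $\theta,\theta'$ and the two laws of $\omega$.
\end{theorem}

Call $X_\delta\ge0$ uniformly integrable if $\lim_{K\to\infty}\limsup_\delta\E(X_\delta-K)_+=0$. Given the laws $\rP_\delta$, define
\[
\theta_c:=\sup\{\theta\ge0:\ Z_\delta(\theta\eps)\text{ is uniformly integrable}\}\in[0,\infty].
\]

\begin{corollary}[Universality]\label{c:univ}
Let $\xi$ be any disorder of strength $\theta$.
\begin{enumerate}
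\item[(a)] $Z_\delta(\xi)$ is uniformly integrable if $\theta<\theta_c$, and is not if $\theta>\theta_c$.
\item[(b)] If $\theta<\theta_c$, then along any sequence $\delta\downarrow0$ the existence and the value of the limit law of $(Z_\delta(\xi),W_\delta)$ depend on $\xi$ only through $\theta$.
\item[(c)] Every sequence $\delta\downarrow0$ has a subsequence along which, for all $\theta>0$ outside a countable set, $Z_\delta(\xi)$ has a limit law that depends on $\xi$ only through $\theta$.
\end{enumerate}
\end{corollary}

\begin{remark}
The last part of Theorem~\ref{t:lind} is uniform in the volume, so it compares free energies. For any pinning model and $\eta\in(0,1)$, the critical curves $h_c$ and $h_c^{G}$ for a general and for a Gaussian $\omega$ therefore satisfy $h_c^G((1-\eta)\beta)\le h_c(\beta)\le h_c^G((1+\eta)\beta)$ for small $\beta$. Hence the asymptotics of $h_c$ proved in \cite{CTT} hold without the concentration assumption on $\omega$ made there.
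\end{remark}

\subsection{Convergence of partition functions}

Assume now that the largest diameter of a cell tends to $0$, and that the indicator of the union of the cells converges in $L^1_{\rm loc}$ to that of an open set $\Omega$. Then $H=L^2(\Omega)$.

The \emph{blocks of level $m$} are the half-open dyadic cubes $B\subset[-m,m)^d$ of side $2^{-m}$ that meet $\Omega$. With $n_B:=|\T_\delta\cap B|$, put
\[
a_B:=n_B^{-1/2}\sum_{x\in\T_\delta\cap B}S_x,\qquad \bw_B:=W(B\cap\Omega)/Leb(B\cap\Omega)^{1/2},
\]
and write $a^m,\bw^m$ for the corresponding finite vectors. Let $\bar S^m$ be obtained from $S$ by averaging over each block of level $m$, with $\bar S^m_x=0$ outside the blocks. Let $\cP_\ell$ be the set of multi-linear polynomials $Y$ on $\T_\delta$ of degree at most $\ell$ with $\|Y\|\le1$. Consider two conditions on the pure system.
\begin{enumerate}
\item[(F1)] For every $m$, the vector $a^m$ converges in law to some $\ba^m$.
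\item[(F2)] For every $\ell$,\quad $\displaystyle\lim_{m\to\infty}\limsup_{\delta\downarrow0}\sup_{Y\in\cP_\ell}\rE_\delta\big[|Y(S)-Y(\bar S^m)|\wedge1\big]=0$.
\end{enumerate}
The first says that the spin field has a continuum limit. The second says that multi-linear observables carry no further information in that limit. Neither requires any moment of the field to be bounded.

\begin{theorem}[Convergence, $L^1$ case]\label{t:L1}
Let $\xi$ be any disorder of strength $\theta$. If $\theta<\theta_c$, then $Z_\delta(\xi)$ converges to a white noise functional if and only if {\rm(F1)} and {\rm(F2)} hold. The limit has mean one and equals
\begin{equation}\label{Zlim}
\bZ_\theta:=\lim_{m\to\infty}\bZ^m_\theta\ \text{ in }L^1,\qquad
\bZ_\theta^m:=\rE\exp\big(\theta\,\ba^m\cdot\bw^m-\tfrac12\theta^2|\ba^m|^2\big),
\end{equation}
where $\rE$ integrates over $\ba^m$ only. If $\theta>\theta_c$, then $Z_\delta(\xi)$ does not converge in law to a variable of mean one.
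\end{theorem}

\begin{proposition}\label{p:K}
If the polynomials $Z_\delta$ satisfy \eqref{K}, then {\rm(F2)} holds.
\end{proposition}

Thus, if the pure field and its correlation functions converge, condition (iii) can be dropped throughout the range $\theta<\theta_c$.

\begin{example}[Random energy model]\label{ex:rem}
Split $\T_\delta\subset(0,1)$ into $M$ groups of $n$ sites, with $L:=n\lambda_\delta^2\to\infty$ and $M=\lceil e^{L/2}\rceil$. Let $S$ equal $\lambda_\delta$ on a uniformly chosen group and $0$ elsewhere. For $k\ge1$ we have $\|Z_\delta^{(k)}\|^2\le L^k/M\to0$, so \eqref{K} holds with the kernels of the constant $1$.

The variable $Z_\delta(\theta\eps)$ is the average of $M$ independent copies of a variable $X$ of mean one, and
\[
M^{1-p}\,\E X^p=\exp\big\{\tfrac12(p-1)(p\theta^2-1+o(1))L\big\}.
\]
The second moment diverges for $\theta>1/\sqrt2$. For $\theta<1$, the von Bahr--Esseen inequality gives \eqref{Bp} for $Z_\delta(\theta\,\cdot)$ with $p$ and $\rho$ close to $1$, and the limit is $1$. For $\theta>1$ and $\theta^{-2}<p<1$ we have $\E Z_\delta(\theta\eps)^p\le M^{1-p}\E X^p\to0$. So $\theta_c=1$, and above it the limit is $0$ although \eqref{Bp} holds with $p=1$.
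\end{example}

\begin{example}[Multiplicative chaos]\label{ex:cone}
Let $\T_\delta=\delta\Z^2\cap((-1,2)\times(1,1/\delta])$ and $\lambda_\delta=\delta$. With $y$ uniform on $[0,1]$, let $S$ be $\delta$ times the indicator of $\{(u,r):|u-y|\le1/(2r)\}$. This is a lattice version of the cone construction of \cite{BM}, and (F1) is clear.

For two independent copies, $\sum_xS_xS'_x$ is at most $3-\log(|y-y'|\vee\delta)$ and converges to the area $R=|y-y'|-1-\log|y-y'|$ common to the two cones. The rescaled kernels converge almost everywhere, and $\limsup\|\bar\psi_\delta^{(k)}\|_{L^2}^2\le\rE R^k=\|\bpsi^{(k)}\|_{L^2}^2$, so \eqref{K} holds. Second moments diverge for $\theta\ge1$, since $\rE e^{\theta^2R}=\infty$. For \eqref{expdis} with Gaussian $\omega$, Kahane's inequality and moment estimates \cite[\S2]{RV} bound $Z_\delta(\xi)$ in $L^p$ for $1<p<2/\theta^2$. Hence $\theta_c\ge\sqrt2$. Theorem~\ref{t:L1} gives convergence for every disorder in the whole subcritical phase $\theta<\sqrt2$.
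\end{example}

\section{Scaling limits of disordered systems}\label{s:models}

In this section $\omega$ is an i.i.d.\ family with mean zero and variance one, and no further moments are assumed. In place of $\Lambda(\beta)$ we use $\kappa(\beta):=\log\E e^{(\beta\omega)\wedge1}$. In each model, $\bZ$ is the continuum partition function constructed in \cite[Section~3]{CSZ}.

\subsection{Disordered pinning model}

Let $\tau$ be a renewal process with $\rP(\tau_1=n)=L(n)n^{-1-\alpha}$ and $\rP(\tau_1<\infty)=1$, where $L>0$ is slowly varying and $\frac12<\alpha<1$. For $\hat\beta>0$ and $\hat h\in\R$ set $\beta_N=\hat\beta L(N)N^{1/2-\alpha}$, $h_N=\hat hL(N)N^{-\alpha}$ and
\[
Z_N:=\rE\exp\sum_{n=1}^N\big(\beta_N\omega_n-\kappa(\beta_N)+h_N\big)\ind_{\{n\in\tau\}} .
\]

\begin{theorem}\label{t:pin}
If $N\,\P(\beta_N\omega>\log N)\to0$, then $Z_N\to\bZ$ in law. Otherwise $(Z_N)$ is not tight.
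\end{theorem}

For constant $L$ the condition reads $\P(\omega>t)=o\big((t^{-1}\log t)^{2/(2\alpha-1)}\big)$.

\subsection{Directed polymer model}

Let $\pi$ be simple random walk on $\Z$, let $\beta_N=\hat\beta N^{-1/4}$, and set $Z_N:=\rE\exp\sum_{n=1}^N(\beta_N\omega(n,\pi_n)-\kappa(\beta_N))$.

\begin{theorem}\label{t:dp}
If $\P(\omega>t)=o\big(t^{-6}(\log t)^{11/2}\big)$, then $Z_N\to\bZ$ in law. Otherwise $(Z_N)$ is not tight.
\end{theorem}

\begin{remark}
For long-range walks, the polynomial tails conjectured in \cite{CSZ} do not suffice. Suppose that $\rP(\pi_1=x)\ge x^{-b}$ for large $x$ and that $\E e^{\beta\omega/b}=\infty$. By Borel--Cantelli, for each $y$ there are infinitely many $x>0$ with $e^{\beta\omega(N,y+x)}>x^b$. Summing over the last step gives $Z_N=\infty$ almost surely.
\end{remark}

\subsection{Random field Ising model}

Let $\Omega\subset\R^2$ be bounded, open and simply connected, with piecewise smooth boundary. Let $\rE^+_\delta$ refer to the critical Ising model on $\T_\delta=\Omega\cap\delta\Z^2$ with $+$ boundary condition. For $\hat\lambda>0$ and $\hat h\in\R$ set $\lambda=\hat\lambda\delta^{7/8}$, $h=\hat h\delta^{15/8}$ and $Z^+_\delta:=\rE_\delta^+\exp\sum_x(\lambda\omega_x+h)\sigma_x$. Here $W_\delta$ is built from $\omega$.

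\begin{theorem}\label{t:ising}
If $\P(|\omega|>t)=o(t^{-16/7})$, then $e^{-\lambda^2|\T_\delta|/2}Z^+_\delta$ converges to the white noise functional $\bZ$. Otherwise no deterministic normalization of $Z_\delta^+$ converges to a non-zero white noise functional.
\end{theorem}

\section{Proof of the Lindeberg principle}\label{s:lind}

\begin{proof}[Proof of Theorem~\ref{t:lind}]
We replace $\xi_x$ by $\xi_x'$ one site at a time. Given the other variables, $Z_\delta=A(1+sz_x)$, where $A\ge0$ and $s\in J_\delta$ is a weighted average of the values of $S_x$. So it suffices to prove the inequalities for $1+s\xi_x$ and $1+s\xi'_x$, for all $x$ and $s$. By Taylor's formula,
\[
(1+y)^p=1+py+\tfrac12p(p-1)y^2f_p(y),\qquad f_p(y):=2\int_0^1(1-r)(1+ry)^{p-2}\dd r .
\]
For $p\in(0,2]$, the function $f_p$ is continuous on $[-1,\infty)$, with $0\le f_p\le2/p$ and $f_p(0)=1$. Hence $\E[\xi_x^2f_p(s\xi_x)]\to\theta^2$ uniformly in $x$ and $s\in J_\delta$. The same quantity for $\xi'$ tends to $\theta'^2>\theta^2$, which proves the first claim.

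For the second, write $\log(1+y)=y-\frac12y^2f_0(y)$ and note that $f_0(y)\le1\vee(1+y)^{-2}$. In the case \eqref{expdis}, $\sup_s\xi_x^2f_0(s\xi_x)\le C(1+\omega_x^2)e^{C\lambda_\delta|\omega_x|}$. The same limits then follow by dominated convergence.
\end{proof}

The next lemma is used both here and in Section~\ref{s:Lp}.

\begin{lemma}\label{l:clt}
Let $\xi,\mu$ be as in Theorem~\ref{t:Lp}, with $\theta=1$, or let $\xi$ be a disorder of strength $\theta$, with $\mu=0$. Then $W_\delta\to W$ on $H$ in finite-dimensional distributions. For $\varphi\in H$ and $c_x:=\sqrt{v_\delta}\,\Pi_\delta\varphi(x)$,
\[
\prod_x\big(1+tc_x(\xi_x+\mu_x)\big)-\exp\Big\{t\big(\theta W_\delta(\varphi)+\langle\varphi,\bmu\rangle\big)-\tfrac12t^2\theta^2\|\varphi\|_{L^2}^2\Big\}\longrightarrow0
\]
in probability, locally uniformly in $t\in\C$.
\end{lemma}

\begin{proof}
For all $A,\eta>0$,
\[
\sum_xc_x^2\,\E[\xi_x^2;|c_x\xi_x|>\eta]\le C\int_{|\Pi_\delta\varphi|>A}(\Pi_\delta\varphi)^2+\|\varphi\|_{L^2}^2\sup_x\E[\xi_x^2;\sqrt{v_\delta}|\xi_x|>\eta/A].
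\]
Since $\Pi_\delta\varphi$ converges in $L^2$, Lindeberg's condition holds. It gives the central limit theorem, and also $\max_x|c_x\xi_x|\to0$ and $\sum_xc_x^2\xi_x^2\to\theta^2\|\varphi\|_{L^2}^2$ in probability. Moreover $\sum_xc_x\mu_x\to\langle\varphi,\bmu\rangle$ and $\sum_xc_x^2\mu_x^2\to0$. Now expand the logarithm of the product to second order.
\end{proof}

On functions of $\eps$, let $T_r$ be the noise operator, defined by $T_r\eps^I=r^{|I|}\eps^I$. For $r\in[0,1]$ it is self-adjoint and a contraction on $L^1$ and $L^\infty$, and $T_rZ_\delta(\theta\eps)=Z_\delta(r\theta\eps)$.

\begin{proof}[Proof of Corollary~\ref{c:univ}]
Adding a constant $t>0$ to $Z_\delta$ amounts to adding an atom at $S=0$. So for strengths $\theta<\theta'$ and small $\delta$, Theorem~\ref{t:lind} gives
\begin{equation}\label{sandwich}
\E\sqrt{t+Z_\delta(\xi')}\le\E\sqrt{t+Z_\delta(\xi)}\qquad\text{for all }t>0 .
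\end{equation}

(a) The function $g_t(z):=(\sqrt{t+z}-\sqrt t)^2=z+2t-2\sqrt t\sqrt{t+z}$ is comparable to $z\wedge(z^2/t)$. Hence $X_\delta$ is uniformly integrable if and only if $\lim_{t\to\infty}\limsup_\delta\E g_t(X_\delta)=0$. By \eqref{sandwich}, this property passes from $Z_\delta(\xi')$ to $Z_\delta(\xi)$. Take one of the two disorders to be a multiple of $\eps$.

(b) Fix $\theta'\in(\theta,\theta_c)$ and let $F=Z_\delta(\theta'\eps)$. Splitting $F$ at height $K$, we get
\[
\|T_rF-T_{r'}F\|_1\le2\E(F-K)_++K\sup_k|r^k-r'^k| .
\]
Thus $\limsup_\delta\|Z_\delta(\theta_+\eps)-Z_\delta(\theta_-\eps)\|_1\to0$ as $\theta_-\uparrow\theta$ and $\theta_+\downarrow\theta$. Applying \eqref{sandwich} on both sides,
\[
\E\sqrt{t+Z_\delta(\xi)}-\E\sqrt{t+Z_\delta(\theta\eps)}\to0 .
\]
These expectations pass to limits in law, because the means are bounded. The function $t\mapsto\E\sqrt{t+X}$ determines the law of $X\ge0$: its derivatives at $t=1$ give the moments of $(1+X)^{-1}$ under the measure $(1+X)^{-1/2}\dd\P$. This proves (b) for $Z_\delta$ alone.

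To include the noise, take $\varphi_1,\dots,\varphi_n\in H$ with $0\le\varphi_i\le1$. Such functions span a dense subspace of $H$. Indeed, $H$ consists of the $L^2$ limits of cell-wise constant functions, so it is stable under truncation. The corresponding products in Lemma~\ref{l:clt}, with $t=1$, are of the form \eqref{Z} with deterministic spins, and are bounded in $L^2$ at every strength. The argument above therefore applies to each non-negative linear combination of them and $Z_\delta$. The laws of these combinations determine the joint law, and Lemma~\ref{l:clt} recovers $W_\delta(\varphi_i)$ from the products.

(c) Choose a subsequence along which $Z_\delta(\theta\eps)$ converges in law to some $X_\theta$ for all rational $\theta$. For each rational $t$, the function $\theta\mapsto\E\sqrt{t+X_\theta}$ is monotone. Discard the countably many points where one of these functions jumps. At any other $\theta$, \eqref{sandwich} shows that $\E\sqrt{t+Z_\delta(\xi)}$ has a limit independent of $\xi$ for each rational $t$. Conclude by tightness.
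\end{proof}

\section{Proof of the convergence in the $L^p$ case}\label{s:Lp}

We start with bounded degrees. For centered variables of unit variance, the inequality $(a+b\mu_x)^2+b^2\le(1+\mu_x^2)(a^2+2b^2)$, applied one site at a time, gives (cf.\ \cite[Lemma~4.1]{CSZ})
\begin{equation}\label{shift}
\E[Y(\xi+\mu)^2]\le2^\ell e^{\sum_x\mu_x^2}\,\|Y\|^2\qquad\text{if }\deg Y\le\ell .
\end{equation}

\begin{lemma}\label{l:finite}
Let $\xi,\mu$ be as in Theorem~\ref{t:Lp} and assume \eqref{K}. Then $\Psi_\delta^{(k)}(\xi+\mu)\to\bPsi^{(k)}$ in law, jointly in $k$ and jointly with $W_\delta\to W$.
\end{lemma}

\begin{proof}
The kernel $\bar\psi_\delta^{(k)}$ is fixed by $\Pi_\delta$ acting on the first variable, so $(\Pi_\delta\otimes\mathrm{Id})\bpsi^{(k)}\to\bpsi^{(k)}$. By symmetry, $\bpsi^{(k)}\in H^{\otimes k}$. It is therefore a limit of linear combinations of kernels $\varphi^{\otimes k}$ with $\varphi\in H$. By \eqref{shift} and the $L^2$ continuity of multiple integrals, it suffices to treat the elementary symmetric polynomials $\sum_{|I|=k}c^Iz^I$ with $c_x=\sqrt{v_\delta}\,\Pi_\delta\varphi(x)$, whose rescaled kernels converge to $\varphi^{\otimes k}$.

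For these, take the coefficient of $t^k$ in Lemma~\ref{l:clt}. Up to an error that vanishes in probability, it is a fixed polynomial of $W_\delta(\varphi)$. By the generating function of the Hermite polynomials, the same polynomial of $W(\varphi)$ is the multiple integral in \eqref{series} with kernel $\varphi^{\otimes k}$.
\end{proof}

The main estimate concerns a single variable.

\begin{lemma}\label{l:complex}
Given $p\in(1,2]$ and $\rho>1$, there are $r_0\in(0,1)$ and $C$ with the following property. Let $\xi$ be centered with variance one, let $|\mu|\le r_0$, and suppose that $\E[\xi^2;|\mu\xi|\le1]\ge\frac12$. Then for all $a,b\in\C$ and all $z$ in $D:=\{z\in\C:\operatorname{dist}(z,[0,1])<r_0\}$,
\[
\E|a+bz(\xi+\mu)|^p\le e^{C\mu^2}\,\E|a+b\rho\xi|^p .
\]
\end{lemma}

\begin{proof}
By homogeneity and continuity we may take $a=1$. The function $\Theta(u):=|1+u|^p-1-p\Re u$ is convex on $\C$ and positive except at $0$, where it vanishes and has a positive definite Hessian. It grows like $|u|^p$. Hence
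\[
c_1\nu(|u|)\le\Theta(u)\le c_2\nu(|u|),\qquad\nu(t):=t^2\wedge t^p .
\]
Write $z=s+z'$ with $s\in[0,1]$ and $|z'|<r_0$, and let $\gamma:=(1-1/\rho)/2$. By convexity,
\[
\Theta\big(bz(\xi+\mu)\big)\le\rho^{-1}\Theta(b\rho\xi)+\gamma\,\Theta(bz'\xi/\gamma)+\gamma\,\Theta(bz\mu/\gamma).
\]
Since $\nu(st)\le s^p\nu(t)$ for $s\le1$, we have $\Theta(bz'\xi/\gamma)\le\Theta(b\rho\xi)$ if $r_0$ is small. Put $V:=\E\Theta(b\rho\xi)$, so that $\E|1+b\rho\xi|^p=1+V$. We obtain
\begin{equation}\label{onesite}
\E|1+bz(\xi+\mu)|^p\le1+(1-\gamma)V+C_1\big(|b\mu|+|b\mu|^p\big).
\end{equation}
This settles the case $\mu=0$. Otherwise let $y:=|b/\mu|$. The last term of \eqref{onesite} is at most $C_1\mu^2(y+r_0^{2p-2}y^p)$, which is $O(\mu^2)$ if $y\le1$. If $y>1$, then on $\{|\mu\xi|\le1\}$ we have $|b\xi|\le y$, and so $\nu(|b\xi|)\ge|b\xi|^2y^{p-2}$. This gives $V\ge\frac12c_1\mu^2y^p$. For small $r_0$, Young's inequality gives
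\[
C_1(y+r_0^{2p-2}y^p)\le\tfrac12\gamma c_1y^p+C .
\]
In both cases \eqref{onesite} is at most $1+V+C\mu^2\le e^{C\mu^2}(1+V)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Lp}]
Let $f_\delta(z):=\Psi_\delta(z(\xi+\mu))$. By \eqref{lindcond}, Lemma~\ref{l:complex} applies at every site when $\delta$ is small. Using it one site at a time, conditionally on the other sites, we get a constant $M$ with
\[
\sup_{z\in D}\E|f_\delta(z)|^p\le e^{C\sum_x\mu_x^2}\,\E|\Psi_\delta(\rho\xi)|^p\le M^p .
\]
Let $\chi$ be the conformal map from the unit disc onto $D$ with $\chi(0)=0$ and $\chi'(0)>0$. By symmetry it has real coefficients, and $r:=\chi^{-1}(1)\in(0,1)$. The $n$-th Taylor coefficient $g_{\delta,n}$ of $f_\delta\circ\chi$ is a linear combination of the variables $\Psi_\delta^{(k)}(\xi+\mu)$, $k\le n$, with weights that depend only on $\chi$. By Cauchy's estimate $\|g_{\delta,n}\|_p\le M$, and therefore
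\begin{equation}\label{summation}
\Big\|\Psi_\delta(\xi+\mu)-\sum_{n\le\ell}r^ng_{\delta,n}\Big\|_p\le\frac{Mr^{\ell+1}}{1-r}.
\end{equation}

Let $g_n$ be the same combination of the $\bPsi^{(k)}$. By Lemma~\ref{l:finite}, $g_{\delta,n}\to g_n$ in law, jointly in $n$ and with the noise. By Fatou's lemma $\|g_n\|_p\le M$. So $z\mapsto\sum_ng_n\,\chi^{-1}(z)^n$ is an $L^p$-valued analytic function on $D$, and by construction its Taylor series at $0$ is \eqref{series}. Its value at $1$ is $\bPsi=\sum_nr^ng_n$. Letting $\delta\downarrow0$ and then $\ell\to\infty$ in \eqref{summation} proves the convergence, also for finitely many families.

By \eqref{summation}, convergence of the $p$-th moments need only be checked in bounded degree. For $p<2$ it follows from \eqref{shift}. For $p=2$ the moments do not depend on the law of $\xi$. We may thus take $\xi_x$ to be $v_\delta^{-1/2}$ times the white noise of the cell of $x$, and then $\Psi_\delta^{(k)}(\xi+\mu)\to\bPsi^{(k)}$ in $L^2$.
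\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:converse}]
We may assume $p\le2$. Suppose that \eqref{K} and \eqref{stable} hold. Theorem~\ref{t:Lp} with $\rho=1/s$ shows that $\Psi_\delta(s\xi)$ converges to a white noise functional $X_s$, jointly in $s<1$. By \eqref{stable} and Fatou's lemma, $X_s$ is Cauchy in $L^1$ as $s\uparrow1$. By \eqref{stable} again, $\Psi_\delta(\xi)$ converges to its limit.

Conversely, let $\Psi_\delta(\xi)$ converge to a white noise functional $X$. Fix $q\in(1,p)$ and $\eta>0$. Choose a finite linear combination $Q$ of multiple integrals with kernels $\varphi^{\otimes k}$, $\varphi\in H$, such that $\|X-Q\|_q<\eta$. Let $Q_\delta$ be the corresponding combination of elementary symmetric polynomials. By the proof of Lemma~\ref{l:finite}, $(\Psi_\delta(\xi),Q_\delta(\xi))\to(X,Q)$ in law. Both components are bounded in $L^p$, so $\|\Psi_\delta(\xi)-Q_\delta(\xi)\|_q<\eta$ for small $\delta$.

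For multi-linear $Y$ and $s\in[0,1]$, convexity at each site gives $\|Y(s\xi)\|_q\le\|Y(\xi)\|_q$. Since $Q_\delta$ satisfies \eqref{stable} and $\eta$ is arbitrary, so does $\Psi_\delta$.

For \eqref{K} we use the inequality of Ricard and Xu \cite{RX}: for $1<q\le2$ and any $\sigma$-field $\mathcal G$,
\[
\|F\|_q^2\ge\|\E[F|\mathcal G]\|_q^2+(q-1)\|F-\E[F|\mathcal G]\|_q^2 .
\]
By induction on the number of sites, it gives $\|Y(\xi)\|_q^2\ge\sum_kc^k\|Y^{(k)}\|^2$ with $c=(q-1)\inf_{\delta,x}\|\xi_x\|_q^2$. Uniform integrability of the squares implies $c>0$. Taking $Y=\Psi_\delta-Q_\delta$, we see that $\bar\psi_\delta^{(k)}$ is eventually within $C_k\eta$ of a convergent family. It is therefore Cauchy in $L^2$.
\end{proof}

\section{Proof of the convergence in the $L^1$ case}\label{s:L1}

Let $(U_x)$ be independent, uniform on $[-1,1]$ and independent of $S$. We write $\bP,\bE$ when both $U$ and $S$ are integrated. For $s\in J_\delta^{\T_\delta}$ put
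\[
\eps^s_x:=\operatorname{sign}(U_x+\theta s_x),\qquad\eps:=\eps^0 .
\]
The signs $\eps_x^s$ are independent with means $\theta s_x$. Abbreviate $\bar S=\bar S^m$. With respect to the uniform law, $\eps^S$ and $\eps^{\bar S}$ have the densities
\[
Z:=Z_\delta(\theta\eps)\qquad\text{and}\qquad\bar Z:=\rE_\delta\prod_x(1+\theta\bar S_x\eps_x).
\]
The variables $\zeta_x:=\eps_x^s-\theta s_x$ are centered, with variance at most one, and
\begin{equation}\label{coupling}
\E(\zeta_x-\eps_x)^2\le\E(\eps^s_x-\eps_x)^2\le2\theta\lambda_\delta .
\end{equation}
Call a random variable $V$, depending on $m$, $\delta$ and $Y\in\cP_\ell$, \emph{negligible} if
\[
\lim_{m\to\infty}\limsup_{\delta\downarrow0}\sup_Y\bE[|V|\wedge1]=0 .
\]
Let (F2)$_\ell$ denote condition (F2) for one value of $\ell$. Note that (F2)$_0$ is trivially true.

\begin{lemma}\label{l:coupling}
Assume {\rm(F1)} and {\rm(F2)}$_{\ell-1}$. For $Y\in\cP_\ell$ set $\Delta:=Y(\theta S)-Y(\theta\bar S)$. Then $Y(\eps^S)-Y(\eps^{\bar S})-\Delta$ is negligible.
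\end{lemma}

\begin{proof}
Let $R(s):=Y(\eps+\theta s)-Y(\theta s)$. Given $\eps$, this is a multi-linear polynomial in $s$ of degree at most $\ell-1$, and $\E\|R\|^2\le(1+\theta^2)^\ell$. By (F2)$_{\ell-1}$, the difference $R(S)-R(\bar S)$ is negligible. It remains to show that $Y(\eps^s)-Y(\eps+\theta s)$ is negligible for $s=S$ and $s=\bar S$.

For fixed $s$, expand $Y(\theta s+z)=\sum_Iy_s(I)z^I$ and set $N(s)^2:=\sum_{I\ne\emptyset}y_s(I)^2=\E R(s)^2$. The variables $\zeta^I-\eps^I$ are orthogonal. Bounding each by a telescopic sum and \eqref{coupling}, we get
\[
\E\big(Y(\eps^s)-Y(\eps+\theta s)\big)^2\le2\theta\lambda_\delta\,\ell^2N(s)^2 .
\]
So it suffices to show that $N(\bar S)$, for fixed $m$, and $N(S)$ are tight as $\delta\downarrow0$, uniformly in $Y$.

By \eqref{shift}, $N(\bar S)^2\le2^\ell e^{\theta^2|a^m|^2}$, which is tight by (F1). Hence $R(\bar S)$ is tight for each $m$. Since $R(S)-R(\bar S)$ is negligible and $R(S)$ does not depend on $m$, $R(S)$ is tight. Bonami's inequality $\E R(s)^4\le9^\ell N(s)^4$ \cite[Chapter~9]{OD} and the Paley--Zygmund inequality give $\P(|R(s)|\ge N(s)/2)\ge9^{-\ell}/2$. Thus $\rP_\delta(N(S)>2K)\le2\cdot9^\ell\,\bP(|R(S)|>K)$, and $N(S)$ is tight.
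\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:L1}]
Non-negative variables of mean one that converge in law to a variable of mean one are uniformly integrable. The claim for $\theta>\theta_c$ thus follows from Corollary~\ref{c:univ}(a).

Let $\theta<\theta_c$. By Corollary~\ref{c:univ}(b) we may take $\xi=\theta\eps$. Write $a=a^m$, and let $w=w(\eps)$ be the vector of block sums $w_B:=n_B^{-1/2}\sum_{x\in\T_\delta\cap B}\eps_x$. It differs from $(W_\delta(\ind_{B\cap\Omega})/Leb(B\cap\Omega)^{1/2})_B$ by $o(1)$ in $L^2$. By \eqref{coupling}, for fixed $m$,
\begin{equation}\label{w}
w(\eps^S)-w(\eps)-\theta a\to0,\qquad w(\eps^{\bar S})-w(\eps)-\theta a\to0\qquad\text{in }L^2 .
\end{equation}

\step{1} \emph{Convergence implies {\rm(F1)}.} Suppose that $Z$ converges to a white noise functional $X$. By uniform integrability and \eqref{w},
\[
\E[Xe^{iu\cdot\bw^m}]=\lim\E[Ze^{iu\cdot w}]=\lim\bE\,e^{iu\cdot w(\eps^S)}=e^{-|u|^2/2}\lim\rE_\delta\,e^{i\theta u\cdot a}.
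\]
The left side is continuous in $u$, so (F1) follows from L\'evy's continuity theorem. We assume (F1) from now on.

\step{2} \emph{Reduction to an $L^1$ estimate.} We have $\bar Z=\rE_\delta\,G_\delta(a,w)$, where
\[
G_\delta(a,w):=\prod_B\Big(1+\frac{\theta a_B}{\sqrt{n_B}}\Big)^{(n_B+\sqrt{n_B}\,w_B)/2}\Big(1-\frac{\theta a_B}{\sqrt{n_B}}\Big)^{(n_B-\sqrt{n_B}\,w_B)/2}.
\]
This function converges locally uniformly to $G(a,w):=e^{\theta a\cdot w-\theta^2|a|^2/2}\le e^{|w|^2/2}$. The contribution of $\{|a|>K\}$ to $\bar Z$ has mean $\rP_\delta(|a|>K)$. Hence $\bar Z-\rE\,G(\ba^m,w)\to0$ in probability, and $\bar Z$ converges to the white noise functional $\bZ_\theta^m$. This limit has mean one, so $\bar Z$ is uniformly integrable for fixed $m$.

Let $(X,W)$ be any subsequential limit in law of $(Z,W_\delta)$. By \eqref{w}, $\E[Zf(w)]-\E[\bar Zf(w)]\to0$ for bounded continuous $f$. Therefore $\E[X|\bw^m]=\bZ_\theta^m$. By martingale convergence, the limit \eqref{Zlim} exists and equals $\E[X|W]$. By Jensen's inequality,
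\begin{equation}\label{ui}
\lim_{K\to\infty}\sup_m\limsup_\delta\E(\bar Z-K)_+=0 .
\end{equation}
Along the subsequence, $\E|Z-\bar Z|\to\E|X-\bZ^m_\theta|$. Consequently $Z$ converges to a white noise functional, necessarily $\bZ_\theta$, if and only if
\begin{equation}\label{tv}
\lim_{m\to\infty}\limsup_{\delta\downarrow0}\E|Z-\bar Z|=0 .
\end{equation}

\step{3} \emph{{\rm(F2)} implies \eqref{tv}.} Fix $\theta'\in(\theta,\theta_c)$, let $r=\theta/\theta'$, and let $F$ be the difference $Z-\bar Z$ at strength $\theta'$. Then $Z-\bar Z=T_rF$. With $g:=\operatorname{sign}(T_rF)$ we have $\E|Z-\bar Z|=\E[F\,T_rg]$.

Let $Y\in\cP_\ell$ be the part of $T_rg$ of degree at most $\ell$, and let $\phi(y):=(-1)\vee(y\wedge1)$. Since $|T_rg|\le1$, we have $\|T_rg-\phi(Y)\|_2\le\|T_rg-Y\|_2\le r^\ell$. Thus
\[
\E|Z-\bar Z|\le|\E[F\phi(Y)]|+Kr^\ell+2\E(|F|-K)_+ .
\]
The first term equals $|\bE[\phi(Y(\eps^S))-\phi(Y(\eps^{\bar S}))]|$, with the signs taken at strength $\theta'$. By (F2) and Lemma~\ref{l:coupling}, it vanishes as $\delta\downarrow0$ and then $m\to\infty$. Now let $\ell\to\infty$, and finally $K\to\infty$, using uniform integrability and \eqref{ui} at strength $\theta'$.

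\step{4} \emph{\eqref{tv} implies {\rm(F2)}.} By induction, assume (F2)$_{\ell-1}$. It suffices to show that the variable $\Delta$ of Lemma~\ref{l:coupling} is negligible. The idea is that adding $\Delta$ to $Y(\eps^{\bar S})$ hardly changes its law, although the two are independent given the block sums.

Let $\hat w$ be $w$ rounded down to a grid, and set $\hat G(a,u):=G(a,u)\ind_{\{|a|,|u|\le K_m\}}$. The law of $(S,\eps^{\bar S})$ has density $G_\delta(a,w)$ with respect to that of $(S,\eps)$, and $a$ and $w(\eps^{\bar S})$ are tight. So we can choose first $K_m$ and then the mesh of the grid, both independent of $\delta$, so that
\begin{equation}\label{round}
\limsup_\delta\bE|G_\delta(a,w)-\hat G(a,\hat w)|\le1/m .
\end{equation}
The limit law of $w(\eps^{\bar S})$ has a density. By \eqref{w}, it follows that $\hat w(\eps^S)=\hat w(\eps^{\bar S})$ with probability tending to one.

Let $t\in[0,1]$ and let $f$ be a complex function on the grid with $|f|\le1$. We write $\approx$ for equality up to an error that vanishes as $\delta\downarrow0$ and then $m\to\infty$, uniformly in $Y,f,t$. With $\Phi(\eps):=f(\hat w(\eps))e^{itY(\eps)}$, relation \eqref{tv} and Lemma~\ref{l:coupling} give
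\[
\bE\,\Phi(\eps^{\bar S})\approx\bE\,\Phi(\eps^S)\approx\bE\big[e^{it\Delta}\Phi(\eps^{\bar S})\big].
\]
Since $\Delta$ is a function of $S$, \eqref{round} turns this into $\E[f(\hat w)A_tB_t]\approx0$, where
\[
A_t:=\E[e^{itY(\eps)}\,|\,\hat w],\qquad B_t:=\rE_\delta\big[\hat G(a,\hat w)(1-e^{it\Delta})\big].
\]
Both are functions of $\hat w$. Optimizing over $f$ gives $\E|A_tB_t|\approx0$.

Fix $K\ge1$ and let $\Gamma:=\{\E[Y(\eps)^2|\hat w]\le K\}$, so that $\P(\Gamma^c)\le1/K$. On $\Gamma$ we have $\Re A_t\ge\frac12$ for $t\le K^{-1/2}$. For these $t$ it follows that $\E[\ind_\Gamma\Re B_t]\approx0$, and by \eqref{round},
\[
\bE\big[G_\delta(a,w)\ind_\Gamma\,(1-\cos t\Delta)\big]\approx0 .
\]
Integrating over $t\in[0,K^{-1/2}]$, we may replace $1-\cos t\Delta$ by $\Delta^2\wedge1$. Since $\E\,G_\delta(a,w)=1$ for every value of $a$,
\[
\rE_\delta[\Delta^2\wedge1]\le\bE\big[G_\delta(a,w)\ind_\Gamma(\Delta^2\wedge1)\big]+\E[\bar Z\ind_{\Gamma^c}].
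\]
The first term is $\approx0$ and the second is at most $K^{-1/2}+\E(\bar Z-\sqrt K)_+$. Let $K\to\infty$ and use \eqref{ui}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:K}]
Let $\psi(I)=\rE_\delta S^I$, and let $\psi^{(k)}$ be the corresponding function on $\T_\delta^k$, zero on the diagonals. Its $\ell^2$ norm $|\psi^{(k)}|$ equals $\|\bar\psi^{(k)}\|_{L^2}$. Since $\rE_\delta a_B^2\le|\psi^{(2)}|+\lambda_\delta^2$, the vector $a^m$ is tight.

It suffices to treat homogeneous $Y$. Write $Y(s)=\langle y,s^{\otimes k}\rangle$, with $y$ symmetric, zero on the diagonals, and $|y|\le1$. Let $A$ be the orthogonal projection $S\mapsto\bar S$ of $\ell^2(\T_\delta)$. Then
\[
Y(S)-Y(\bar S)=\langle g,S^{\otimes k}\rangle,\qquad g:=y-A^{\otimes k}y,\qquad|g|\le1 .
\]
On tuples with a repeated entry, $g=-A^{\otimes k}y$. This function vanishes outside the products of blocks, and on $B_1\times\dots\times B_k$ it is a constant of size at most $\prod_in_{B_i}^{-1/2}$. By inclusion-exclusion, these tuples contribute a bounded linear combination of products of sums $\sum_{x\in B}(S_x/\sqrt{n_B})^j$, with $j\ge2$ in at least one factor. Such a factor is at most $\lambda_\delta^j$, and the factors with $j=1$ are tight. So this contribution vanishes in probability for fixed $m$, uniformly in $Y$.

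The other tuples contribute $Q(S)$, where $Q(s)=\sum_{|I|=k}q(I)s^I$ and $q=k!\,g$. Given $S$, let $S'_x\in\{\pm\lambda_\delta\}$ be independent with means $S_x$. Multi-linear moments are unchanged, and by Jensen's inequality
\[
\rE_\delta Q(S)^2\le\rE\,Q(S')^2=\sum_{I,I'}q(I)q(I')\,\lambda_\delta^{2|I\cap I'|}\,\psi(I\triangle I').
\]
By Cauchy--Schwarz and \eqref{K}, the pairs with a given intersection $I_0\ne\emptyset$ contribute at most $C_k\lambda_\delta^2\sum_{I\supseteq I_0}q(I)^2$. The sum over $I_0$ is $O(\lambda_\delta^2)$. Since $A^{\otimes k}g=0$, the disjoint pairs contribute
\[
\langle g\otimes g,\psi^{(2k)}\rangle\le|\psi^{(2k)}-A^{\otimes2k}\psi^{(2k)}| .
\]
By \eqref{K}, the upper limit of the right side is at most the $L^2$ distance from $\bpsi^{(2k)}$ to the step functions on products of sets $B\cap\Omega$ of level $m$. This distance vanishes as $m\to\infty$.
\end{proof}

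\section{Proofs for the three models}\label{s:proofmodels}

In each model, let $\Psi$ be the polynomial with coefficients $\beta^{|I|}\rE[\sigma^I]$. Here $\sigma$ is the indicator of the renewal set, the indicator of the graph of the walk, or the Ising field, and $\beta$ stands for $\beta_N$ or $\lambda$. It is proved in \cite[Sections~6--8]{CSZ} that \eqref{K} holds and that $\sum_IC^{|I|}\psi(I)^2$ stays bounded for every $C$. Theorem~\ref{t:Lp} with $p=2$ therefore gives the following fact.
\begin{enumerate}
\item[($*$)] Let $\zeta_x=\zeta(\omega_x)$, where $\zeta(\omega)\to\omega$ in $L^2$. Suppose that $\beta\,\E\zeta$ equals $h_N+o(L(N)N^{-\alpha})$, $0$ or $h+o(\delta^{15/8})$, respectively. Then $\Psi(\zeta)$ converges to the white noise functional $\bZ$.
\end{enumerate}
The remaining work concerns the large values of $\omega$. Note that $\kappa(\beta)=O(\beta^2)$, and that by dominated convergence
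\begin{equation}\label{trunc}
\beta^{-1}\big(e^{(\beta\omega)\wedge1-\kappa(\beta)}-1\big)\to\omega\quad\text{in }L^2\text{ as }\beta\to0 .
\end{equation}

\subsection{Disordered pinning model}

\begin{proof}[Proof of Theorem~\ref{t:pin}]
The sequence $b_N:=\beta_N^{-1}\log N$ is regularly varying with positive index. So the condition $N\P(\omega>Ab_N)\to0$ holds for all $A>0$ or for none.

Suppose that it holds, and let $\eta=(1-\alpha)/2$. With probability tending to one, $Z_N=\Psi(\zeta)$ with
\[
\zeta:=\beta_N^{-1}\big(e^{(\beta_N\omega)\wedge(\eta\log N)-\kappa(\beta_N)+h_N}-1\big).
\]
For each $c\in(0,1)$ we eventually have $1/\beta_N\ge b_{\lfloor N^{c}\rfloor}$. Hence $\P(\beta_N\omega>1)\le N^{-1+o(1)}$. Lowering the cutoff from $\eta\log N$ to $1$ therefore changes $\beta_N\zeta$ by a variable with mean at most $N^{\eta-1+o(1)}=o(L(N)N^{-\alpha})$ and second moment at most $N^{2\eta-1+o(1)}=o(\beta_N^2)$. By \eqref{trunc}, fact $(*)$ applies.

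Suppose that the condition fails. Along a subsequence, with probability bounded below, some $n\le N$ has $\beta_N\omega_n>4\log N$. On this event $Z_N\ge\frac12N^4\,\rP(\tau_1=n)\rP(\tau_1>N)\ge N$ for large $N$.
\end{proof}

\subsection{Directed polymer model}

\begin{proof}[Proof of Theorem~\ref{t:dp}]
Write $\beta=\beta_N$, and let $\tilde Z_N\le Z_N$ be defined with $(\beta\omega)\wedge1$ in place of $\beta\omega$. By \eqref{trunc} and $(*)$, $\tilde Z_N\to\bZ$ in law.

\step{1} \emph{Sufficiency.} We show that $Z_N-\tilde Z_N\to0$ in probability. Let $\eta=1/10$. For a path $\pi$, let $K$ be the number of $n\le N$ with $\beta\omega(n,\pi_n)>1$, and let $V:=\sum_{n\le N}(\beta\omega(n,\pi_n)-\eta\log N)_+$.

Let $\mathcal G$ be generated by the variables $(\beta\omega-1)_+$. Given $\mathcal G$, the weights $e^{\beta\omega-\kappa(\beta)}$ are independent. At a site with $\beta\omega\le1$ the conditional mean is at most $1$. At any other site the weight is at most $N^{2\eta}e^{(\beta\omega-\eta\log N)_+}$. Hence
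\begin{equation}\label{cs}
\E[Z_N-\tilde Z_N|\mathcal G]\le\rE[N^{2\eta K}e^V;K\ge1]\le\rE[N^{4\eta K};K\ge1]^{1/2}\,\rE[e^{2V}]^{1/2}.
\end{equation}
Since $\P(\beta\omega>1)\le N^{-3/2+o(1)}$, the mean of $\rE[N^{4\eta K};K\ge1]$ is at most $(1+N^{4\eta-3/2+o(1)})^N-1$, which tends to $0$.

For the last factor, let $r_j:=2^j\sqrt{\log N}$, and let $V_j$ be the sum of $(\beta\omega-\eta\log N)_+$ over all sites with $n\le N$ and $|x|\le r_j\sqrt N$. The tail assumption gives
\[
\P(\beta\omega>\eta\log N)=o\big(N^{-3/2}(\log N)^{-1/2}\big),\qquad\E(\beta\omega-\eta\log N)_+=o\big(N^{-3/2}(\log N)^{1/2}\big).
\]
So $\P(V_0>0)\to0$, and $\P(V_j>r_j^2/32)\le2^{-j}o(1)$ uniformly in $j$. Outside these events, the bound $\rP(\max_{n\le N}|\pi_n|>r\sqrt N)\le2e^{-r^2/2}$ gives
\[
\rE[e^{2V}]\le1+\sum_{j\ge1}2e^{2V_j-r_j^2/8}\le1+\sum_{j\ge1}2e^{-r_j^2/16}\le C .
\]
Thus \eqref{cs} vanishes in probability, and so does $Z_N-\tilde Z_N$.

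\step{2} \emph{Necessity.} Let $\mathcal D$ be the set of sites $z=(n,x)$ with $N/2\le n\le N$, $|x|\le\sqrt{N\log N}$ and $n+x$ even. By Stirling's formula, $\rP(\pi_n=x)\ge N^{-2}$ on $\mathcal D$ for large $N$. Let $A_z:=\{\beta\omega_z>3\log N\}$. If the tail condition fails, then $s:=\sum_{z\in\mathcal D}\P(A_z)\ge c$ along a subsequence.

Let $\tilde Z_z$ be the truncated partition function of the walk conditioned to visit $z$, with the weight at $z$ omitted. It has mean one and is independent of $A_z$. Its second moment is at most the mean of $e^{C\ell/\sqrt N}$, where $\ell$ counts the meetings of two independent conditioned walks.

To bound this mean, split time at $\lfloor n/2\rfloor$ and at $n$, and use H\"older's inequality. The bridge is also a bridge of the walk with drift $x/n$. By the local limit theorem, its first half, and its second half read backwards, have bounded densities with respect to walks with drift $\pm x/n$. After time $n$ the walk is free. So it suffices to consider two independent walks with a common starting point and a common drift in $[-\frac12,\frac12]$. They meet at time $j$ with probability at most $C/\sqrt j$. Expanding $e^{C\ell/\sqrt N}$ over the meeting times then gives the finite bound $\sum_kC^k/\Gamma(1+k/2)$.

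By the Paley--Zygmund inequality, $\P(\tilde Z_z\ge\frac12)\ge c$. The number of $z\in\mathcal D$ for which both $A_z$ and $\{\tilde Z_z\ge\frac12\}$ occur has mean at least $cs$ and second moment at most $s+s^2$. It is therefore positive with probability bounded below along the subsequence. On that event $Z_N\ge\frac14N^{-2}N^3$.
\end{proof}

\subsection{Random field Ising model}

\begin{proof}[Proof of Theorem~\ref{t:ising}]
Put $b_x:=\lambda\omega_x+h$. Then $Z_\delta^+=\Psi(\zeta)\prod_x\cosh b_x$, where $\zeta=\lambda^{-1}\tanh b\to\omega$ in $L^2$.

Assume the tail condition, and let $g(y):=y^2\wedge|y|^3$. Since $2<16/7<3$, integrating the tail gives $\E g(b)=o(\lambda^{16/7})=o(\delta^2)$. As $|\tanh y-y|\le g(y)$, we get $\lambda\E\zeta=h+o(\delta^2)$, and $(*)$ applies. For the prefactor, let $u_x:=\frac12b_x^2\ind_{\{|b_x|\le1\}}$. Then
\[
|\log\cosh b_x-u_x|\le Cg(b_x),\qquad\E u_x=\tfrac12\lambda^2+o(\delta^2),\qquad\E u_x^2\le\E g(b)=o(\delta^2).
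\]
There are $O(\delta^{-2})$ sites, so $\sum_x(\log\cosh b_x-\frac12\lambda^2)\to0$ in probability. This proves the first claim.

Now suppose that the tail condition fails, and fix a large $A$. Along a sequence $\delta\downarrow0$ we have $s:=|\T_\delta|\,\P(\lambda|\omega|>A)\ge c$. Form $\omega'$ by choosing a uniform site $x$ and resampling $\omega_x$ conditionally on $\lambda|\omega_x|>A$. The law of $\omega'$ has density $s^{-1}\#\{y:\lambda|\omega_y|>A\}$ with respect to that of $\omega$, and this density is bounded in $L^2$. So events of small probability for $\omega$ have small probability for $\omega'$. In particular $\delta\max_y|\omega'_y|\to0$ in probability, and $W_\delta(\varphi)$ changes by $o(1)$ in probability for bounded $\varphi$.

Suppose that $c_\delta Z^+_\delta$ converges to a white noise functional $X$. For any $\eta>0$ and small $\delta$, outside an event of probability $\eta$, it is then within $\eta$ of a fixed bounded continuous function of finitely many $W_\delta(\varphi)$ with bounded $\varphi$. By the previous paragraph,
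\[
c_\delta Z_\delta^+(\omega')-c_\delta Z_\delta^+(\omega)\to0\qquad\text{in probability.}
\]
On the other hand, if the field at $x$ is set to zero, each value of $\sigma_x$ has Gibbs probability at least an absolute constant $c_0>0$, whatever the other fields are. With probability tending to one, $|b_x|\le1$ and $|b'_x|\ge A-1$. Then $Z^+_\delta(\omega')\ge c_0e^{A-2}Z_\delta^+(\omega)\ge2Z_\delta^+(\omega)$ if $A$ is large. The two statements together force $X=0$.
\end{proof}

\end{document}
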